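\documentclass[11pt,twoside]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Alph{thmI}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{dfn*}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cl}{\mathcal L}
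\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\ca}{\mathcal A}
\newcommand{\ct}{\mathcal T}
\newcommand{\sing}{\mathsf S}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\defin}[1]{\textbf{\emph{#1}}}

\begin{document}

\title[Betti numbers of lattices without uniform discreteness]{Betti numbers of lattices in locally compact groups without uniform discreteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Farber sequence of lattices in a locally compact group $G$. We prove that their Betti numbers, divided by the covolume, converge to the $\ell^2$-Betti numbers of $G$ whenever $G$ is almost connected, a finite product of linear algebraic groups over local fields of characteristic zero, or an S-adic Lie group of finite type. The lattices may have torsion, and they need not be cocompact or uniformly discrete. For an arbitrary group of finite type we bound the error by a quantity which measures how the lattices collapse in amenable directions. We show that the error can be infinite, even for torsion free cocompact lattices in the product of $\br$ with the automorphism group of a tree.
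\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $G$ be a unimodular, locally compact, second countable (l.c.s.c.) group with Haar measure $\lambda$ and identity component $G_0$. For a lattice $\Gamma<G$ put $b_i(\Gamma)=\dim_\bq H_i(\Gamma;\bq)$ and $\Gamma^g=g^{-1}\Gamma g$. The lattice approximation problem for $b_i$ asks for which sequences of lattices one has
\begin{equation}\tag{$*$}\label{eq:approx}
\lim_n\frac{b_i(\Gamma_n)}{\covol(\Gamma_n)}=\beta_i(G),
\end{equation}
where $\beta_i(G)$ is the $i$-th $\ell^2$-Betti number of $G$, see \cite{KPV}. The model is L\"uck's theorem \cite{Luck} on chains of finite index normal subgroups.

\begin{dfn*}
A sequence of lattices $\{\Gamma_n\}_n$ is \emph{Farber} if for every compact $K\subseteq G$
\[\lambda\left(\{\Gamma_ng\in\Gamma_n\backslash G\colon \Gamma_n^g\cap K\not\subseteq\{1\}\}\right)=o(\covol(\Gamma_n)).\]
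It is \emph{nowhere thin}, or \emph{uniformly discrete}, if some neighborhood of the identity meets every conjugate of every $\Gamma_n$ trivially.
\end{dfn*}

For nowhere thin Farber sequences, \eqref{eq:approx} was proved in \cite{7s} for semisimple Lie groups and in \cite{PST} for totally disconnected groups of finite type; see also \cite{GL}. Carderi \cite{Car} treated all groups $G$ such that $G/G_0$ acts properly and cocompactly on a contractible simplicial complex. For a Farber sequence of torsion free cocompact lattices in such a group, he showed that the lower limit is at least $\beta_i(G)$, and that \eqref{eq:approx} holds if the sequence is nowhere thin.

More is known for center-free semisimple real Lie groups. Ab\'ert, Bergeron, Biringer and Gelander \cite{ABBG} proved \eqref{eq:approx} for all Farber sequences of torsion free lattices. Results which allow torsion were obtained for hyperbolic orbifolds of dimension two and three in \cite{FR}, and for families of arithmetic lattices in \cite{FHR}. For the number of generators in higher rank, torsion was recently handled by Slutsky \cite{Slu}.

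The statement one would like to have is that the Farber condition alone implies \eqref{eq:approx}. We prove it for almost connected groups and for S-adic Lie groups of finite type. We also show that for general groups it fails, even when the lattices are torsion free and cocompact.

A totally disconnected group $D$ is \emph{of type $\mathrm{FP}_m$} (over $\bq$) if there is an exact sequence of $D$-modules $P_m\to\dots\to P_0\to\bq\to0$ in which each $P_j$ is a finite sum of permutation modules $\bq[D/U]$ with $U$ compact open, see \cite{CW}. This holds for all $m$ if $D$ acts properly and cocompactly on a contractible simplicial complex, and in particular if $D$ is compact. Some finiteness condition is needed for \eqref{eq:approx} already when $G$ is discrete and finitely generated \cite{LO}.

\begin{thmI}\label{thm:A}
Let $G$ be a unimodular l.c.s.c.\ group such that $G/G_0$ is of type $\mathrm{FP}_{i+1}$, and let $\{\Gamma_n\}_n$ be any Farber sequence of lattices of $G$. Then
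\[\beta_i(G)\leq\liminf_n\frac{b_i(\Gamma_n)}{\covol(\Gamma_n)}.\]
Moreover \eqref{eq:approx} holds in each of the following cases.
\begin{enumerate}
\item The group $G/G_0$ has a compact open normal subgroup. This covers almost connected groups and real Lie groups.
\item The group $G/G_0$ has an open subgroup which is a finite product of $p$-adic Lie groups, for various primes $p$. This covers S-adic Lie groups, that is, local products of real and $p$-adic Lie groups.
\item The group $G_0$ is a semisimple Lie group modulo a compact normal subgroup, and the finite subgroups of the $\Gamma_n$ have uniformly bounded order.
\item The sequence is nowhere thin.
\end{enumerate}
\end{thmI}

In (1) and (2) nothing is assumed about the lattices beyond the Farber condition. For algebraic groups the finiteness condition can be removed as well.

\begin{thmI}\label{thm:B}
Let $G=\prod_v\mathbf G_v(k_v)$ be a finite product of linear algebraic groups over local fields of characteristic zero. Then \eqref{eq:approx} holds for every $i$ and every Farber sequence of lattices of $G$.
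\end{thmI}

\subsection*{Collapse in amenable directions}
These results come from a general estimate. Fix an open almost connected subgroup of $G$ and let $A$ be its amenable radical. The \emph{weight} $w(\Gamma)$ of a lattice $\Gamma<G$ is the inverse of the covolume of $\Gamma\cap A$ in $A$, see Definition \ref{dfn:weight}. For a sequence of lattices put
\[\kappa=\lim_{t\to\infty}\limsup_n\frac1{\covol(\Gamma_n)}\int_{\{\Gamma_ng\,\colon\,w(\Gamma_n^g)>t\}}w(\Gamma_n^g)\,d\lambda\ \in[0,\infty].\]

\begin{thmI}\label{thm:C}
Let $G$ be a unimodular l.c.s.c.\ group such that $G/G_0$ is of type $\mathrm{FP}_{i+1}$. There is a constant $C$ such that every Farber sequence of lattices satisfies
\[\beta_i(G)\leq\liminf_n\frac{b_i(\Gamma_n)}{\covol(\Gamma_n)}\leq\limsup_n\frac{b_i(\Gamma_n)}{\covol(\Gamma_n)}\leq\beta_i(G)+C\kappa.\]
\end{thmI}

Thus cusps, short geodesics and singularities in the semisimple directions never obstruct the approximation. We do not claim that $\kappa=0$ is necessary for \eqref{eq:approx}, but the error term cannot be omitted.

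\begin{thmI}\label{thm:D}
Let $L$ be a connected linear Lie group which contains a lattice and has no nontrivial compact normal subgroup. Assume that $L$ is not semisimple. Then there are a locally finite regular tree $\ct$ and a Farber sequence of torsion free lattices in $G=L\times\aut(\ct)$ such that
\[\beta_1(G)=0\quad\text{and}\quad\lim_n\frac{b_1(\Gamma_n)}{\covol(\Gamma_n)}=\infty.\]
For $L=\br$ the lattices are cocompact.
\end{thmI}

So ``nowhere thin'' cannot simply be deleted from the theorem of \cite{Car}. Together with Theorem \ref{thm:A}(3) we obtain a dichotomy. Let $L$ be as in the first sentence of Theorem \ref{thm:D}. Then \eqref{eq:approx} holds for all torsion free Farber sequences, in all groups $G$ with $G_0\cong L$ and $G/G_0$ of type $\mathrm{FP}_m$ for all $m$, if and only if $L$ is semisimple.

\subsection*{Sketch of the proofs}
In Section \ref{sec:orb} we bound the homology of a locally symmetric orbifold, relative to a thick subset, by the volume of a neighborhood of the complement of that subset. The absolute bound is due to Gromov \cite{BGS} for manifolds and to Samet \cite{Sam} for orbifolds, and a localized form for manifolds is the key to \cite{ABBG}. From Gromov's proof we take the idea of pushing points from singular submanifolds towards the thick part. From Gelander \cite{Gel} we take the idea of a Morse function which blows up along these submanifolds. In place of displacement functions we use the norms of the logarithms of the short elements, which are convex functions of Kempf--Ness type \cite{KN}. This treats elliptic and hyperbolic elements alike.

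Section \ref{sec:weight} transfers the bound to general groups by dividing out amenable radicals, as Gelander and Slutsky \cite{GS} did for the number of generators. In Section \ref{sec:l2} we show that the thick part contributes exactly $\beta_i(G)$. As in \cite{Car}, the limit is identified through a cross section and the theorems of \cite{Gab,KPV}; we construct the cross section from a point process, as in \cite{AM}. In Section \ref{sec:sadic} we prove that in an S-adic group all conjugates of a lattice have comparable weights, so that $\kappa=0$. Section \ref{sec:counter} contains the counterexamples.

\section{The thin part of a locally symmetric orbifold}\label{sec:orb}

Let $\fs$ be a real semisimple Lie algebra without compact ideals, and let $X$ be its symmetric space with the metric given by the Killing form. The group $\aut(\fs)$ acts on $X$ faithfully, properly and transitively. In this section $C$ stands for constants which depend only on $\fs$, and $\cn_r(Z)$ is the open $r$-neighborhood of $Z$.

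Suppose that a discrete group $\Lambda$ acts properly on a pair of spaces $O\subseteq W$, and let $V$ be a finite dimensional $\bq\Lambda$-module. We write $H_*^\Lambda(W,O;V)$ for the homology of the relative rational singular chain complex tensored over $\bq\Lambda$ with $V$, and $h^\Lambda(W,O;V)$ for its total dimension. Stabilizers are finite, so the chain modules are projective and this is the usual equivariant homology.

\begin{thm}\label{thm:orb}
Let $\Lambda<\aut(\fs)$ be a lattice. Let $Z\subseteq X$ be a possibly empty $\Lambda$-invariant set such that $d(\gamma x,x)\geq6$ for all $x\in Z$ and $\gamma\in\Lambda\setminus\{1\}$. Then there is a $\Lambda$-invariant open set $O$ with $Z\subseteq O\subseteq\cn_2(Z)$ such that for every $V$
\[h^\Lambda(X,O;V)\leq C\dim V\cdot\vol\left(\Lambda\backslash\cn_1(X\setminus Z)\right).\]
\end{thm}

If $\fs=0$, then $X$ is a point, of volume $1$, and the theorem is trivial. So assume $\fs\neq0$.

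\subsection{Norms on the Lie algebra}
A point $x\in X$ determines a Cartan involution $\theta_x$, with $(-1)$-eigenspace $\fp_x=T_xX$, and a norm $|\xi|_x^2=-\mathrm{Kil}(\xi,\theta_x\xi)$ on $\fs$. The adjoint of $\ad\xi$ is $-\ad\theta_x\xi$. We write $\exp\xi$ for $e^{\ad\xi}$; this isometry moves $x$ by at most $|\xi|_x$. If $v\in\fp_x$ and $\xi=\sum\xi_\alpha$ is the decomposition into eigenvectors of $\ad v$, then
\begin{equation}\label{eq:convex}
|\xi|^2_{\exp(tv)x}=\sum_\alpha e^{-2\alpha t}|\xi_\alpha|_x^2,\qquad|\alpha|\leq|v|_x.
\end{equation}
Hence $x\mapsto|\xi|_x^2$ is convex with gradient $2[\xi,\theta_x\xi]$, and $\log|\xi|_x$ is $1$-Lipschitz in $x$. The minimum set of this function is
\[Y(\xi)=\{x\in X\colon[\xi,\theta_x\xi]=0\},\]
the set of points at which $\ad\xi$ is a normal operator. If $Y(\xi)$ is not empty, then $\xi$ is semisimple. For $\ft\subseteq\fs$ put $Y(\ft)=\bigcap_{\xi\in\ft}Y(\xi)$, so that $Y(\emptyset)=X$.

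\begin{lem}\label{lem:min}
Let $\ft$ be a set of commuting elements with centralizer $\fz$, and assume that $Y=Y(\ft)$ is not empty.
\begin{enumerate}
\item We have $Y=\{x\colon\theta_x\fz=\fz\}$. It is a complete totally geodesic submanifold with $T_yY=\fz\cap\fp_y$.
\item If $\eta\in\fz$, then the gradient of $|\eta|^2$ is tangent to $Y$ along $Y$, and $|\eta|_{\pr_Yx}\leq|\eta|_x$ for all $x$. Here $\pr_Y$ is the nearest point projection.
\end{enumerate}
\end{lem}
\begin{proof}
A normal operator has the same kernel as its adjoint, so $\theta_x\fz=\fz$ for $x\in Y$. Conversely, if $\theta_x\fz=\fz$ and $\xi\in\ft\subseteq\fz$, then $\theta_x\xi\in\fz$ commutes with $\xi$. The function \eqref{eq:convex} is constant if $[v,\xi]=0$ and strictly convex otherwise. Hence $Y=\exp(\fz\cap\fp_y)y$ for every $y\in Y$, which gives (1).

For $y\in Y$ we have $[\eta,\theta_y\eta]\in\fz\cap\fp_y$. Along a geodesic ray normal to $Y$, the convex function $|\eta|^2$ therefore starts with derivative zero, and so it does not decrease.
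\end{proof}

Since $\fs$ has no compact ideals, $\fp_x$ generates $\fs$. So $Y(\xi)\neq X$ for $\xi\neq0$.

\subsection{Strata and cores}
By the theorem of Zassenhaus and Kazhdan--Margulis \cite[Theorem 8.16]{Rag}, there is $0<\delta<1/\dim\fs$ with the following property. For every $x$, the map $\exp$ is injective on $\{|\xi|_x\leq3\delta\}$, and the elements of this ball whose exponentials lie in a given discrete subgroup generate a nilpotent subalgebra. A semisimple element of $\fs$ is central in any nilpotent subalgebra containing it. Hence
\begin{equation}\label{eq:commute}
\exp\xi,\exp\eta\in\Lambda,\quad|\xi|_x,|\eta|_x\leq3\delta,\quad\xi\text{ semisimple}\quad\Longrightarrow\quad[\xi,\eta]=0.
\end{equation}
Put $m(\xi)=\inf_x|\xi|_x$ and
\begin{gather*}
\cl=\{\xi\neq0\colon\exp\xi\in\Lambda,\ m(\xi)<\delta/100\},\\
\cl_x=\{\xi\in\cl\colon|\xi|_x<\delta\},\qquad\cm_x=\{\xi\in\cl\colon x\in Y(\xi)\}\subseteq\cl_x.
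\end{gather*}
As $x$ ranges over a unit ball, only finitely many elements occur in the sets $\cl_x$. The elements of $\cm_x$ commute by \eqref{eq:commute}.

\begin{dfn}
A \defin{stratum} is a set $Y=Y(\cm_x)$. For such $Y$ put $\cm_Y=\{\xi\in\cl\colon Y\subseteq Y(\xi)\}$, which equals $\cm_x$. The \defin{open part} and the \defin{core} of $Y$ are
\[Y^\circ=\{y\in Y\colon\cm_y=\cm_Y\},\qquad Y^c=\{y\in Y\colon\cl_y=\cm_Y\}.\]
We denote by $\Lambda_Y$ the stabilizer of $Y$, and by $\Lambda_Y'$ its abelian normal subgroup generated by $\exp\cm_Y$.
\end{dfn}

The strata form a locally finite family and their open parts partition $X$. The space $X$ itself is a stratum, with $\cm_X=\emptyset$. Since $e^4<100$, we have
\begin{equation}\label{eq:gap}
Y\cap\cn_4(Y^c)\subseteq Y^\circ.
\end{equation}

\begin{lem}\label{lem:morse}
Every $\Lambda_Y$-invariant open neighborhood of $Y^c$ in $Y^\circ$ contains a $\Lambda_Y$-equivariant deformation retract of $Y^\circ$ which contains $Y^c$.
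\end{lem}
\begin{proof}
Consider the $\Lambda_Y$-invariant $C^2$ function on $Y^\circ$
\[f(y)=\sum_{\xi\in\cl\setminus\cm_Y}\frac{\max(\delta^2-|\xi|_y^2,0)^3}{|\xi|_y^2-m(\xi)^2}.\]
Its zero set is $Y^c$. It tends to infinity at the points of $Y\setminus Y^\circ$, so its sublevel sets are closed in $Y$. On a sublevel set, the norms of all nonzero $\xi$ with $\exp\xi\in\Lambda$ are bounded below. As $\Lambda$ is a lattice, the image of a sublevel set in $\Lambda\backslash X$ is relatively compact \cite[Theorem 1.12]{Rag}. The map $\Lambda_Y\backslash Y\to\Lambda\backslash X$ is proper by local finiteness. So the sublevel sets are compact modulo $\Lambda_Y$, and $\{f\leq a\}$ lies in the given neighborhood for small $a>0$. The gradient flow retracts $Y^\circ$ onto $\{f\leq a\}$, once we know that all critical points lie in $Y^c$.

Let $y$ be a critical point. Every $\xi\in\cl_y$ commutes with $\cm_Y$ by \eqref{eq:commute}, so the gradient of $|\xi|^2$ at $y$ is tangent to $Y$. Writing $M_\xi=\ad\xi$, we get
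\[\sum_{\xi\in\cl_y\setminus\cm_Y}c_\xi[M_\xi,M_\xi^*]=0\qquad\text{with all }c_\xi>0.\]
By Lie's theorem the $M_\xi$ are upper triangular in a common orthonormal basis of $\fs\otimes\mathbb C$. The first diagonal entry of the sum is then $\sum_\xi c_\xi\sum_{j>1}|(M_\xi)_{1j}|^2$. So the first row of each $M_\xi$ vanishes off the diagonal, and by induction each $M_\xi$ is diagonal. Thus every $\xi$ in the sum lies in $\cm_y=\cm_Y$. The sum is therefore empty, and $y\in Y^c$.
\end{proof}

\begin{lem}\label{lem:mult}
If $p\in Y^c$, then the elements $\gamma\in\Lambda$ with $d(\gamma p,p)\leq12$ lie in at most $C$ cosets $\gamma\Lambda'_Y$. In particular, for $p\in X^c$ the image of the ball $B(p,1/2)$ in $\Lambda\backslash X$ has volume at least $1/C$.
\end{lem}
\begin{proof}
Cut the compact set $\{g\in\aut(\fs)\colon d(gp,p)\leq12\}$ into pieces such that any $g,h$ in the same piece satisfy $g^{-1}h=\exp\xi$ with $|\xi|_p<\delta/100$. By homogeneity $C$ pieces suffice. If moreover $g,h\in\Lambda$, then $\xi=0$ or $\xi\in\cl_p=\cm_Y$.
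\end{proof}

We call $P\subseteq Y^c$ \emph{separated} if $d(\gamma p,p')\geq2$ for all distinct $p,p'\in P$ and all $\gamma\in\Lambda_Y$.

\begin{lem}\label{lem:nerve}
Let $P\subseteq Y^c$ be a maximal separated set. For every finite dimensional $\bq\Lambda_Y$-module $V$ we have $h^{\Lambda_Y}(Y^\circ;V)\leq C|P|\dim V$.

If $Y=X$, and $P_0\subseteq P$ is such that $O=\cn_2(\Lambda P_0)$ lies in $X^c$, then $h^\Lambda(X^\circ,O;V)\leq C|P\setminus P_0|\dim V$.
\end{lem}
\begin{proof}
For $p\in P$ let $F_p=\exp(\operatorname{span}_\br\cm_Y)p$. The span of $\cm_Y$ lies in the center of the centralizer of $\cm_Y$, and this center is $\theta_p$-stable. So $F_p=\exp(\mathfrak a)p$ for an abelian subspace $\mathfrak a$ of $T_pY$; that is, $F_p$ is a flat in $Y$. Choosing a basis of the span inside $\cm_Y$, we see that $F_p\subseteq\cn_1(\Lambda'_Yp)$.

Put $W_p=Y\cap\cn_2(F_p)$. This set is convex and $\Lambda_Y'$-invariant, and it lies in $Y^\circ$ by \eqref{eq:gap}. The sets $\gamma W_p$, indexed by $P\times\Lambda_Y/\Lambda'_Y$, cover $Y^c$. Let $W$ be their union. By Lemma \ref{lem:morse}, the equivariant homology of $W$ surjects onto that of $Y^\circ$. In the second statement the same holds relative to $O$.

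The nerve of this cover has degree at most $C$. Indeed, if $\gamma W_{p'}$ meets $W_p$, we can change $\gamma$ within its coset so that $d(\gamma p',p)<6$. As $P$ is separated, there are at most $C$ choices of $p'$. For each of them there are at most $C$ cosets, by Lemma \ref{lem:mult}. So the nerve has at most $C|P|$ orbits of simplices.

Nonempty intersections of members of the cover are convex. The stabilizer of a simplex contains $\Lambda'_Y$ with finite index, and $\Lambda'_Y$ is a finitely generated abelian group of rank at most $\dim X$. Hence each orbit of simplices contributes at most $2^{\dim X}\dim V$ to the first page of the equivariant Mayer--Vietoris spectral sequence. This proves the first bound. In the second statement, $O$ is the union of the members indexed by $P_0\times\Lambda$. Only simplices with a vertex in $(P\setminus P_0)\times\Lambda$ contribute to the relative spectral sequence.
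\end{proof}

\subsection{Counting the cores}
Let $X^\partial$ be the set of $z\in X^c$ such that $|\xi|_z=\delta$ for some $\xi\in\cl$.

\begin{lem}\label{lem:push}
Let $Y\neq X$ be a stratum and let $y\in Y^c$. There are a stratum $Y_1\supsetneq Y$ and a point $z\in Y_1^c$ such that $\pr_Yz=y$ and $Y=Y(\ft')$ for a set $\ft'$ of semisimple elements $\xi\in\cl$ with $|\xi|_z\leq\delta$. If $Y_1=X$, then $z\in X^\partial$.
\end{lem}
\begin{proof}
Among the sets $Y(\ft)$ with $\ft\subseteq\cm_Y$ which strictly contain $Y$, choose a minimal one and call it $Y_1$. We may take $\ft=\{\xi\in\cm_Y\colon Y_1\subseteq Y(\xi)\}$. Then $\cm_Y\setminus\ft$ is not empty, and by minimality $Y_1\cap Y(\xi)=Y$ for each $\xi\in\cm_Y\setminus\ft$.

Follow a geodesic ray in $Y_1$ which starts at $y$ and is normal to $Y$. Along it the norm of every $\xi\in\cm_Y\setminus\ft$ increases strictly to infinity. Let $z$ be the first point at which all these norms are at least $\delta$. One of the elements, say $\xi_0$, has $|\xi_0|_z=\delta$. Put $\ft'=\ft\cup\{\xi_0\}$, so that $Y(\ft')=Y$.

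Let $\eta\in\cl_z$. By \eqref{eq:commute} it commutes with $\ft'$, and Lemma \ref{lem:min} gives $|\eta|_y\leq|\eta|_z<\delta$. Hence $\eta\in\cl_y=\cm_Y$, and by the choice of $z$ we have $\eta\in\ft$. Therefore $\cl_z=\cm_z=\ft$. This says that $Y_1$ is a stratum and that $z\in Y_1^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orb}]
Put $\mathbf v=\vol(\Lambda\backslash\cn_1(X\setminus Z))$. Nontrivial elements of $\Lambda$ move the points of $\cn_2(Z)$ by at least $2>\delta$, so $\cn_2(Z)\subseteq X^c\setminus X^\partial$. Choose a maximal separated subset $P_0$ of $Z$, and extend it to a maximal separated subset $P$ of $X^c$. Then $O=\cn_2(\Lambda P_0)$ lies between $Z$ and $\cn_2(Z)$, and $P\setminus P_0\subseteq X\setminus Z$. By Lemma \ref{lem:mult} we have $|P\setminus P_0|\leq C\mathbf v$. So Lemma \ref{lem:nerve} gives
\begin{equation}\label{eq:top}
h^\Lambda(X^\circ,O;V)\leq C\mathbf v\dim V.
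\end{equation}

In the same way, there is a union $Q_0$ of at most $C\mathbf v$ orbits such that $X^\partial\subseteq\cn_1(Q_0)$. For $p\in X$ let $\mathcal Y(p)$ be the collection of nonempty sets $Y(\ft)$, where $\ft$ consists of semisimple elements $\xi\in\cl$ with $|\xi|_p\leq3\delta$. All these elements commute, so the complexified centralizer of $\ft$ is a sum of some of their joint eigenspaces. By Lemma \ref{lem:min}(1) we get $|\mathcal Y(p)|\leq2^{\dim\fs}$. Define
\[Q_{k+1}=Q_k\cup\{\pr_Yp\colon p\in Q_k,\ Y\in\mathcal Y(p)\}.\]

We claim that if $Y$ is a stratum of codimension $k\geq1$, then each $y\in Y^c$ is at distance less than $1$ from $\pr_Yp$, for some $p\in Q_{k-1}$ with $Y\in\mathcal Y(p)$. Take $z$ and $\ft'$ as in Lemma \ref{lem:push}. By induction on $k$, or by the choice of $Q_0$ if $Y_1=X$, there is $p\in Q_{k-1}$ with $d(p,z)<1$. The elements of $\ft'$ have norm at most $e\delta<3\delta$ at $p$, so $Y\in\mathcal Y(p)$. Since $\pr_Y$ is $1$-Lipschitz, the claim follows.

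There are at most $C\mathbf v$ orbits of pairs $(Y,p)$ with $p\in Q_{\dim X}$ and $Y\in\mathcal Y(p)$. A separated subset of $Y^c$ has at most one point in each $\Lambda_Y$-orbit of open unit balls. So if we choose a maximal separated set $P_Y\subseteq Y^c$ for one stratum $Y\neq X$ in each $\Lambda$-orbit, then
\begin{equation}\label{eq:count}
\sum_Y|P_Y|\leq C\mathbf v.
\end{equation}

Let $X_k$ be the union of the open parts of the strata of codimension at most $k$. For $x'$ near $x$ we have $\cm_{x'}\subseteq\cm_x$. Hence $X_k$ is open, and $X_k\setminus X_{k-1}$ is a closed submanifold of $X_k$, namely the disjoint union of the $Y^\circ$ of codimension $k$. The Thom isomorphism gives
\[H_j^\Lambda(X_k,X_{k-1};V)\cong\bigoplus_YH_{j-k}^{\Lambda_Y}(Y^\circ;V\otimes\epsilon_Y).\]
Here the sum is over the orbits of strata of codimension $k$, and $\epsilon_Y$ is the orientation character of the normal bundle. As $X_0=X^\circ$, the theorem follows from \eqref{eq:top}, \eqref{eq:count}, Lemma \ref{lem:nerve} and the exact sequences of triples.
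\end{proof}

\section{The weight of a lattice}\label{sec:weight}

From now on $G$ is a unimodular l.c.s.c.\ group and $\pi\colon G\to G/G_0$ is the quotient map. Constants may depend on $G$, on the degree $i$ and on auxiliary choices, but never on a lattice.

\subsection{Definition}
The quotient of $G_0$ by its maximal compact normal subgroup is a Lie group. Let $\fs$ be obtained from the Lie algebra of this group by dividing out first the radical and then the compact ideals. Conjugation gives a continuous homomorphism $\rho\colon G\to\aut(\fs)$ which maps $G_0$ onto the identity component. So $G$ acts on the symmetric space $X$ of $\fs$, and $G_0$ acts transitively. Fix $o\in X$.

Put $J=\ker\rho$ and $A_0=J\cap G_0$. The group $A_0$ is the amenable radical of $G_0$. Fix a Haar measure $\lambda_J$ on $J$. It is invariant under conjugation by $G$, because $G$ and $G/J$ are unimodular. For a compact open subgroup $U<G/G_0$ put
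\[H_U=\pi^{-1}(U),\qquad A_U=J\cap H_U.\]
The quotient $A_U/A_0$ is compact, and $A_U$ is the amenable radical of the almost connected group $H_U$.

A lattice in a connected Lie group meets the amenable radical in a lattice and projects to a lattice in the quotient \cite[Lemma 2.1]{GS}. This extends to almost connected groups, by dividing out a compact normal subgroup and passing to a subgroup of finite index. If $\Gamma<G$ is a lattice, then $\Gamma\cap H_U$ is a lattice in the open subgroup $H_U$. Hence $\Gamma\cap A_U$ is a lattice in $A_U$, and $\rho(\Gamma\cap H_U)$ is a lattice in $\aut(\fs)$.

\begin{dfn}\label{dfn:weight}
The \defin{weight} of $\Gamma$ is $w_U(\Gamma)=\lambda_J\left((\Gamma\cap A_U)\backslash A_U\right)^{-1}$.
\end{dfn}

We have $w_U(g\Gamma g^{-1})=w_{g^{-1}Ug}(\Gamma)$, and for $U'\leq U$
\begin{equation}\label{eq:change}
\frac{w_{U'}(\Gamma)}{w_U(\Gamma)}=\frac{[A_U:A_{U'}]}{[\Gamma\cap A_U:\Gamma\cap A_{U'}]}\in\big[1,[U:U']\big].
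\end{equation}
So a change of $U$ affects the weight only by a bounded factor. We fix one $U$ and write $w=w_U$. If $K\subseteq A_U$ is compact, then the fibers of the map $K\to(\Gamma\cap A_U)\backslash A_U$ have at most $|\Gamma\cap KK^{-1}|$ elements. Hence
\begin{equation}\label{eq:wbound}
w(\Gamma)\leq|\Gamma\cap KK^{-1}|/\lambda_J(K).
\end{equation}

Finally, let $g\in G$ and $\Lambda=\rho(\Gamma\cap gH_Ug^{-1})$. Integration along the fibers of $H_U\to H_U/A_U$ gives, for every $\Lambda$-invariant Borel set $W\subseteq X$,
\begin{equation}\label{eq:fiber}
\vol(\Lambda\backslash W)=c_U\int_{\{\Gamma g'\,\colon\,g'\in gH_U,\ g'o\in W\}}w_U(\Gamma^{g'})\,d\lambda,
\end{equation}
where $c_U$ does not depend on $\Gamma$, $g$ or $W$.

\subsection{A linear bound}

\begin{lem}\label{lem:solv}
Let $N$ be a virtually solvable group which acts properly on a contractible manifold or complex of dimension $d$. Then $\dim H_*(N;V)\leq2^d\dim V$ for every $\bq N$-module $V$.
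\end{lem}
\begin{proof}
By the transfer we may assume that $N$ is solvable. Its rational homological dimension is at most $d$, and it equals the Hirsch length by Stammbach's theorem \cite{Sta}. An abelian group of Hirsch length $h$ contains $\bz^h$ with torsion quotient, so it satisfies the bound with $2^h$. Now apply the Hochschild--Serre spectral sequence along the derived series.
\end{proof}

For the rest of this section and in the next one, assume that $G/G_0$ is of type $\mathrm{FP}_{i+1}$. Fix a partial resolution $P_*$ of length $i+1$ as in the definition. Write $P_j=\bq[\Sigma_j]$ and $\Sigma=\bigsqcup_j\Sigma_j$. The $G$-set $\Sigma$ has finitely many orbits, with representatives $\sigma_1,\dots,\sigma_m$, and its stabilizers are groups of the form $H_{U'}$.

\begin{prop}\label{prop:linear}
For every lattice $\Gamma<G$, every finite dimensional $\bq\Gamma$-module $V$ and every $j\leq i$,
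\[\dim H_j(\Gamma;V)\leq C\dim V\int_{\Gamma\backslash G}w(\Gamma^g)\,d\lambda.\]
\end{prop}
\begin{proof}
By the spectral sequence of $P_*$ and Shapiro's lemma, the left side is at most $\sum_{\sigma\in\Gamma\backslash\Sigma}\dim H_*(\Gamma_\sigma;V)$.

The group $\Gamma_\sigma\cap J$ is a discrete amenable subgroup of the almost connected group $G_\sigma$. Modulo a finite normal subgroup it lies in a Lie group with finitely many components. By the Tits alternative, applied to the adjoint representation, it is virtually solvable. It acts properly on the quotient of $G_\sigma$ by a maximal compact subgroup, which is a Euclidean space of bounded dimension. By Lemma \ref{lem:solv}, the module $V'=H_*(\Gamma_\sigma\cap J;V)$ has dimension at most $C\dim V$.

The Hochschild--Serre spectral sequence and Theorem \ref{thm:orb}, with $Z=\emptyset$, now give
\[\dim H_*(\Gamma_\sigma;V)\leq\dim H_*(\rho(\Gamma_\sigma);V')\leq C\dim V\cdot\vol(\rho(\Gamma_\sigma)\backslash X).\]
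It remains to sum over $\sigma$ using \eqref{eq:fiber} and \eqref{eq:change}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C} when $A_0$ is not compact]
A unimodular group with a noncompact amenable closed normal subgroup has vanishing $\ell^2$-Betti numbers \cite[Corollary E]{KPV}. So $\beta_i(G)=0$. In \eqref{eq:wbound} we can take $\lambda_J(K)$ arbitrarily large. By the Farber condition, $w(\Gamma_n^g)$ therefore tends to $0$ in probability on $\Gamma_n\backslash G$. The upper limit of its mean is then at most $\kappa$, and Proposition \ref{prop:linear} applies.
\end{proof}

\section{\texorpdfstring{$\ell^2$}{l2}-Betti numbers}\label{sec:l2}

In this section we prove Theorem \ref{thm:C} when $A_0$ is compact. Fix a proper, compatible, left invariant metric $d$ on $G$. For a lattice $\Gamma$ put
\[T_R=\{g\in G\colon d(\gamma g,g)>R\text{ for all }\gamma\in\Gamma\setminus\{1\}\}.\]
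A point at distance at most $r$ from a point of $T_{R+2r}$ lies in $T_R$. A sequence is Farber exactly when, for every $R$, the relative measure of $\Gamma_n\backslash(G\setminus T_R)$ tends to $0$.

\subsection{Two chain complexes}
Let $K_*$ be the rational chain complex whose basis in degree $j$ is the set of tuples $(g_0,\dots,g_j)\in G^{j+1}$. Its complex of coinvariants $K_\Gamma$ computes $H_*(\Gamma;\bq)$. The \emph{location} of a tuple is the set of its entries.

For an open set $O\subseteq X$, let $\sing_*(O)$ be spanned over $\bq$ by the singular simplices in $O$ of diameter less than $1$. These small chains compute the same homology as all singular chains. Our second complex is $E_*=\sing_*(X)\otimes P_*$.

Since $A_0$ is compact, $G$ acts properly on $X\times\Sigma$, and the points $(o,\sigma_l)$ represent the orbits. For $\sigma\in G\sigma_l$ define the nonempty compact set
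\[[x,\sigma]=\{g\in G\colon g(o,\sigma_l)=(x,\sigma)\}.\]
By properness and invariance, there is a constant $c$ such that
\begin{equation}\label{eq:c}
\operatorname{diam}([x,\sigma]\cup[x',\sigma'])\leq c\quad\text{if }d(x,x')\leq2\text{ and }\sigma'\text{ equals }\sigma\text{ or occurs in }\partial\sigma.
\end{equation}
The \emph{location} of a basis element $s\otimes\sigma$ of $E_*$ is $[x,\sigma]$, where $x$ is the first vertex of $s$. In both complexes, the location of a chain is the union of the locations of its terms. We call a map \emph{controlled} if the union of the locations of a basis element $e$ and of its image has diameter bounded in terms of the diameter of the location of $e$. The bound must not depend on the lattice.

\begin{lem}\label{lem:control}
For every lattice $\Gamma$ there are controlled $\Gamma$-equivariant chain maps $\varphi\colon E_*\to K_*$ and $\psi\colon K_*\to E_*$ in degrees at most $i+1$. There is also a controlled $\Gamma$-equivariant homotopy $h$ with $1-\varphi\psi=\partial h+h\partial$ in degrees at most $i$.
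\end{lem}
\begin{proof}
Both complexes have the following property: for every $r$ there is $r'$ such that a reduced cycle of degree at most $i$ located in a ball $B(g,r)$ bounds a chain located in $B(g,r')$. For $K_*$, take the cone from $g$. For $E_*$ we may assume $g=1$. The cycle then lies in $\sing_*(B)\otimes P'_*$, where the ball $B\subseteq X$ and the finite dimensional subcomplex $P'_*$ depend only on $r$. By exactness there is a finite dimensional subcomplex $P''_*\supseteq P'_*$ in which all reduced cycles of $P'_*$ of degree at most $i$ bound. As $B$ is contractible, the K\"unneth formula shows that our cycle bounds in $\sing_*(B)\otimes P''_*$.

We now construct $\varphi$, $\psi$ and $h$ by induction on the degree, on one basis element $e$ from each $\Gamma$-orbit. In degree $0$, the maps $\varphi$ and $\psi$ send $e$ to a basis element whose location meets that of $e$. At every other step the required boundary is a reduced cycle located near $e$, and we fill it using the property above. In each case we then average over the stabilizer of $e$ in $\Gamma$, which is finite and preserves the location of $e$.
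\end{proof}

The locations of the basis elements of $E_*$ have bounded diameter. So there is $r_0$ such that the tuples in any $\varphi(e)$ have diameter at most $r_0$ and lie within $r_0$ of the location of $e$.

\begin{lem}\label{lem:fill}
For every $r$ there is $s_0$, independent of $\Gamma$, with the following property. If an $i$-cycle of $K_\Gamma$ made of tuples of diameter at most $r$ is a boundary, then it bounds a chain of tuples of diameter at most $s_0$.
\end{lem}
\begin{proof}
If $z=\partial b$, then $z=\partial(\varphi\psi b+hz)$.
\end{proof}

\begin{prop}\label{prop:thin}
There are $R'$ and $C$ such that the following holds for every lattice $\Gamma$. The classes in $H_i(\Gamma;\bq)$ which are represented by cycles of tuples in $T_2$ of diameter at most $r_0$ form a subspace of codimension at most
\[C\int_{\Gamma\backslash(G\setminus T_{R'})}w(\Gamma^g)\,d\lambda.\]
\end{prop}
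\begin{proof}
Put $R=3c+2r_0+2$. For $\sigma\in\Sigma_j$ let
\[Z_\sigma=\{x\in X\colon[x,\sigma]\subseteq T_{R+2c(j+1)}\}.\]
If $\gamma\in\Gamma_\sigma$ moves a point $x\in Z_\sigma$ by less than $6$, then by \eqref{eq:c} it moves the points of $[x,\sigma]$ by at most $3c$, and so $\gamma=1$. Thus Theorem \ref{thm:orb} applies to $\Lambda_\sigma=\rho(\Gamma_\sigma)$ and $Z_\sigma$. It gives open sets $O_\sigma$, which we choose so that $O_{\gamma\sigma}=\gamma O_\sigma$.

Let $x\in O_\sigma\subseteq\cn_2(Z_\sigma)$. By \eqref{eq:c} we have $[x,\sigma]\subseteq T_R$, and $x\in Z_{\sigma'}\subseteq O_{\sigma'}$ for every $\sigma'$ which occurs in $\partial\sigma$. So
\[F_*=\bigoplus_{\sigma\in\Sigma}\sing_*(O_\sigma)\otimes\sigma\]
is a $\Gamma$-invariant subcomplex of $E_*$ located in $T_R$. The map $\varphi$ sends it to chains of tuples in $T_2$ of diameter at most $r_0$. By Lemma \ref{lem:control}, the map $\varphi_*\colon H_i(E_\Gamma)\to H_i(K_\Gamma)$ is onto. The codimension in the statement is therefore at most $\dim H_i((E/F)_\Gamma)$. Filtering by the degree in $P_*$, we bound this dimension by
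\[\sum_{\sigma\in\Gamma\backslash\Sigma}h^{\Lambda_\sigma}(X,O_\sigma;\bq)\leq C\sum_{\sigma\in\Gamma\backslash\Sigma}\vol\left(\Lambda_\sigma\backslash\cn_1(X\setminus Z_\sigma)\right).\]
If $x\in\cn_1(X\setminus Z_\sigma)$, then by \eqref{eq:c} the set $[x,\sigma]$ is disjoint from $T_{R'}$, where $R'=R+2c(i+3)$. We conclude by \eqref{eq:fiber} and \eqref{eq:change}.
\end{proof}

\subsection{The thick part}
Let $\{\Gamma_n\}_n$ be a Farber sequence and put $v_n=\covol(\Gamma_n)$. In the set $T_2$ of $\Gamma_n$, choose a maximal $\Gamma_n$-invariant subset $\Xi_n$ whose points are at mutual distance at least $2$. Every point of $T_2$ is within $2$ of a point of $\Xi_n$. The open unit balls around the points of $\Xi_n$ are disjoint, so for every $R$
\begin{equation}\label{eq:net}
|\Gamma_n\backslash\Xi_n|=O(v_n),\qquad|\Gamma_n\backslash(\Xi_n\setminus T_R)|=o(v_n).
\end{equation}
Let $K^{n,r}\subseteq K_{\Gamma_n}$ be the subcomplex spanned by the tuples in $\Xi_n$ of diameter at most $r$. For $r\leq s$ let $\nabla_n(r,s)$ be the rank of $H_i(K^{n,r})\to H_i(K^{n,s})$.

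\begin{prop}\label{prop:thick}
Every subsequence has a further subsequence along which $\nabla(r,s)=\lim_n\nabla_n(r,s)/v_n$ exists for all $r\leq s$ outside a countable set, and
\[\sup_r\inf_{s\geq r}\nabla(r,s)=\beta_i(G).\]
\end{prop}
\begin{proof}
The subsets of $G$ whose points are at mutual distance at least $2$ form a compact metrizable $G$-space in the Chabauty topology. Let $\nu_n$ be the law of $g^{-1}\Xi_n$ for a uniformly random $\Gamma_ng$. It is $G$-invariant. Pass to a subsequence along which $\nu_n\to\nu$. By the Farber condition, $\nu$-almost every configuration meets the closed ball of radius $2$ around $1$, and so is not empty. We only use values of $r$ and $s$ which almost surely do not occur as distances in the configuration. This excludes countably many values.

Take the product of $\nu$ with an essentially free probability measure preserving action of $G$. The points whose configuration $\Xi$ contains $1$ form a cross section $\Omega$. Let $\mathcal R$ be its equivalence relation; the $\mathcal R$-class of a point is identified with $\Xi$. By \cite[Theorem A]{KPV} and ergodic decomposition,
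\[\beta_i(G)=\beta_i(\mathcal R)/\covol(\Omega).\]
The Rips complexes of $\Xi$ are uniformly locally bounded and exhaust a contractible $\mathcal R$-complex. By \cite[\S3]{Gab}, $\beta_i(\mathcal R)$ is the $\sup_r\inf_s$ of the von Neumann dimension of the closure of the image of reduced $\ell^2$-homology in degree $i$, from scale $r$ to scale $s$. Here we may use tuples instead of oriented simplices, since the natural chain equivalence between the two is bounded.

It remains to identify $\nabla(r,s)$ with this dimension divided by $\covol(\Omega)$. Let $q$ be the coordinate projection which kills the tuples of diameter at most $r$. Then
\[\nabla_n(r,s)=\dim K^{n,r}_i-\rk(\partial|K_i^{n,r})-\rk(\partial|K^{n,s}_{i+1})+\rk(q\partial|K^{n,s}_{i+1}),\]
and the same formula holds for von Neumann dimensions. Each of the four terms is the rank of an integer matrix $M_n$ of size $O(v_n)$, whose rows and columns have bounded $\ell^1$-norms. For such matrices L\"uck's argument \cite{Luck} applies: if all normalized traces $\operatorname{tr}((M_n^*M_n)^k)/v_n$ converge to the corresponding von Neumann traces, then the normalized ranks converge to the von Neumann rank.

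By \eqref{eq:net} we have $\operatorname{tr}((M_n^*M_n)^k)=\sum_{y\in\Gamma_n\backslash\Xi_n}f(\Xi_n,y)+o(v_n)$. Here $f(\Xi,y)$ is the sum of the diagonal entries at the tuples starting with $y$, computed in the complex of $\Xi$ itself. For $u\in C_c(G)$ of integral $1$, unfolding gives
\[\frac1{v_n}\sum_{y\in\Gamma_n\backslash\Xi_n}f(\Xi_n,y)=\int\sum_{y\in\Xi}u(y)f(\Xi,y)\,d\nu_n(\Xi).\]
The integrand is bounded, and it is continuous $\nu$-almost everywhere by the choice of $r$ and $s$. So the right side converges to the integral against $\nu$. That integral is the von Neumann trace divided by $\covol(\Omega)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Pass to any subsequence along which $b_i(\Gamma_n)/v_n$ converges to some $b\in[0,\infty]$, and then to a further one as in Proposition \ref{prop:thick}. We have to show that $\beta_i(G)\leq b\leq\beta_i(G)+C\kappa$.

Choose a $\Gamma_n$-equivariant map $\eta\colon G\to G$ which is the identity on $\Xi_n$ and outside $T_2$, sends $T_2$ to $\Xi_n$, and moves points by at most $2$. It induces a chain map of the free resolution $K_*$, and this map acts as the identity on $H_*(\Gamma_n;\bq)$.

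For the upper bound take $r\geq r_0+4$. Applying $\eta$, we see that the subspace in Proposition \ref{prop:thin} lies in the image of $H_i(K^{n,r})$. So for all $s\geq r$ and $t>0$,
\[b_i(\Gamma_n)\leq\nabla_n(r,s)+Ct\,\lambda\left(\Gamma_n\backslash(G\setminus T_{R'})\right)+C\int_{\{w(\Gamma_n^g)>t\}}w(\Gamma_n^g)\,d\lambda.\]
The middle term is $o(v_n)$. Hence $b\leq\inf_s\nabla(r,s)+C\kappa\leq\beta_i(G)+C\kappa$.

For the lower bound fix $r$, let $s_0\geq r$ be as in Lemma \ref{lem:fill}, and take $s\geq s_0+4$. Let $z$ be an $i$-cycle of $K^{n,r}$ which vanishes in $H_i(\Gamma_n;\bq)$. Apply $\eta$ to the filling given by Lemma \ref{lem:fill}. We obtain $z=\partial a_1+\partial a_2$, where $a_1\in K^{n,s}$ and every tuple in $a_2$ has diameter at most $s$ and an entry outside $T_2$. So in $K^{n,s}$ the cycle $z$ is homologous to $z-\partial a_1=\partial a_2$, which only involves tuples in $\Xi_n\setminus T_{2+2s}$. By \eqref{eq:net} these tuples span a space of dimension $o(v_n)$. It follows that $\nabla_n(r,s)\leq b_i(\Gamma_n)+o(v_n)$. Thus $\inf_s\nabla(r,s)\leq b$ for every $r$, that is, $\beta_i(G)\leq b$.\qed

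\section{S-adic groups}\label{sec:sadic}

The main result of this section is the following.

\begin{thm}\label{thm:sadic}
Assume that $G$ is compactly generated, and that $G/G_0$ has an open subgroup which is a finite product of $p$-adic Lie groups. Then there is $C$ such that $w(g\Gamma g^{-1})\leq Cw(\Gamma)$ for every lattice $\Gamma<G$ and every $g\in G$.
\end{thm}

We write $\asymp$ for equality up to a factor which is bounded above and below independently of $\Gamma$ and $g$.

\subsection{A formula for the weight}
The subgroup $\pi(J)$ is open and normal in $G/G_0$, since $JG_0$ is the preimage under $\rho$ of the identity component. So we can choose $U=\prod_pU_p\leq\pi(J)$, where $p$ runs over finitely many distinct primes and $U_p$ is a uniform pro-$p$ group.

We use the following standard facts \cite{DDMS}. There is a homeomorphism $\exp\colon\fu_p\to U_p$, where $\fu_p$ is a $\bz_p$-lattice in the Lie algebra $\fg_p$. For a subalgebra $\fl\subseteq\fg_p$, the set $\exp(\fl\cap\fu_p)$ is a subgroup whose Haar measure is the image of the additive one. Every closed subgroup of $U_p$ with Lie algebra $\fl$ is an open subgroup of it. Conjugation induces a continuous linear action of $G$ on $\fg_p$. The identity $g\exp(\xi)g^{-1}=\exp(g\xi)$ holds for $\xi$ in a neighborhood of $0$, which can be chosen uniformly for $g$ in a compact set.

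For a lattice $\Gamma$, let $\Delta=\Delta(\Gamma)$ be the closure of $\pi(\Gamma\cap J)$. It is normalized by $\Gamma$, and $\Delta\cap U=\prod_p(\Delta\cap U_p)$. Let $\fl_p=\fl_p(\Gamma)$ be the Lie algebra of $\Delta\cap U_p$. Let $\omega_p\in\bigwedge\fg_p$ span the top exterior power of $\fl_p$, and let $\tau_p(\Gamma)\in(0,1]$ be the relative measure of $\exp^{-1}(\Delta)$ in $\fl_p\cap\fu_p$. We give $\bigwedge\fg_p$ the norm defined by $\fu_p$.

\begin{lem}\label{lem:formula}
There is a continuous homomorphism $\chi\colon G\to\br_{>0}$ such that
\[\frac{w(g\Gamma g^{-1})}{w(\Gamma)}=\chi(g)\prod_p\frac{\tau_p(g\Gamma g^{-1})}{\tau_p(\Gamma)}\cdot\frac{\|\omega_p\|}{\|g\omega_p\|}.\]
\end{lem}
\begin{proof}
Let $\mu$ and $\mu_\Delta$ be left Haar measures on $G/G_0$ and $\Delta$. For compact open subgroups $U''\leq U'\leq\pi(J)$, the two indices in \eqref{eq:change} are $[U':U'']$ and $[\Delta\cap U':\Delta\cap U'']$. So, as a function of $U'\leq\pi(J)$, the weight $w_{U'}(\Gamma)$ is proportional to $\mu_\Delta(\Delta\cap U')/\mu(U')$.

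Take $U'=g^{-1}Ug$. Then $\mu_\Delta(\Delta\cap U')$ is proportional to the product over $p$ of $\tau_p(g\Gamma g^{-1})$ times the additive measure of $\fl_p\cap g^{-1}\fu_p$. This last measure is proportional to $\|g\omega_p\|^{-1}$. The lemma follows with $\chi(g)=\mu(U)/\mu(g^{-1}Ug)$.
\end{proof}

\subsection{Contracted and bounded directions}
Fix $p$ and drop it from the notation. For $a\in G$ write $\fg=\fg_a^-\oplus\fg_a^+$, where the eigenvalues of $a$ have modulus less than $1$ on $\fg_a^-$ and at least $1$ on $\fg_a^+$. Let $q_a$ be the projection onto $\fg_a^-$. It is a polynomial in the operator $a$.

\begin{lem}\label{lem:contract}
For every $a\in G$ there is an open neighborhood $V_a$ of $0$ such that every lattice satisfies $q_a\fl\subseteq\fl$ and $\exp(q_a\fl\cap V_a)\subseteq\Delta$.
\end{lem}
\begin{proof}
Choose $V_a$ so that $a^n\exp(\xi)a^{-n}=\exp(a^n\xi)$ for all $n\geq0$ and $\xi\in V_a\cap\fg_a^-$. Assume first that $a^{n_k}=\varepsilon_k\gamma_k$ with $n_k\to\infty$, $\varepsilon_k\to1$ and $\gamma_k\in\Gamma$. Then $a^{n_k}\fl=\varepsilon_k\fl$ converges to $\fl$.

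The space $\fl$ is the sum of $\fl\cap\fg_a^-$ and the graph of a linear map from a subspace of $\fg_a^+$ to $\fg_a^-$. Under $a^n$ the norm of this map tends to $0$. So every limit of the spaces $a^n\fl$ is $q_a$-invariant, and hence $q_a\fl\subseteq\fl$.

Now let $\xi\in q_a\fl\cap V_a$. The vectors $\gamma_k\xi=\varepsilon_k^{-1}a^{n_k}\xi$ lie in $\fl$ and tend to $0$. So $\gamma_k\exp(\xi)\gamma_k^{-1}=\exp(\gamma_k\xi)$ lies in $\Delta$ for large $k$. Since $\Gamma$ normalizes $\Delta$, we get $\exp\xi\in\Delta$.

For a general lattice $\Gamma$, Poincar\'e recurrence on $G/\Gamma$ gives elements $h_k\to1$ such that each $h_k\Gamma h_k^{-1}$ satisfies our assumption. The inclusion $q_ah_k\fl\subseteq h_k\fl$ passes to the limit. If $\xi\in q_a\fl\cap V_a$, then $\exp(q_ah_k\xi)\in h_k\Delta h_k^{-1}$ for large $k$, and in the limit $\exp\xi\in\Delta$.
\end{proof}

Let $\ca\subseteq\operatorname{End}(\fg)$ be the $\bq_p$-span of the nonempty products of the $q_a$. This algebra is normalized by $G$. It preserves every $G$-submodule of $\fg$, and by Lemma \ref{lem:contract} it preserves every $\fl(\Gamma)$. Fix a compact symmetric generating set $Q$ of $G$.

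\begin{lem}\label{lem:idem}
There are an idempotent $e\in\ca$ and an ultrametric norm on $\fb=\ker e$ such that, for every $s\in Q$, the map $\xi\mapsto(1-e)s\xi$ is an isometry of $\fb$.
\end{lem}
\begin{proof}
Fix a composition series of the $G$-module $\fg$ and let $F$ be one of its factors.

Suppose that $\ca$ acts as zero on $F$. Then all eigenvalues of all elements of $G$ on $F$ have modulus $1$, so their traces are bounded. The span of $G$ in $\operatorname{End}(F)$ is a semisimple algebra, and its trace form is nondegenerate. It follows that $G$ is bounded on $F$, and so preserves a norm on $F$.

Suppose that $\ca$ does not act as zero on $F$. The radical of its image in $\operatorname{End}(F)$ is nilpotent and normalized by $G$, so it vanishes by irreducibility. The image of $\ca$ is thus semisimple and has a unit. This unit is a nonzero idempotent which commutes with $G$, so it is the identity of $F$.

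A generic element of $\ca$ is therefore invertible on all factors of the second kind, and it is zero on those of the first kind. Let $e$ be the projection onto the invertible part in its Fitting decomposition. It is a polynomial without constant term in this element, so $e\in\ca$.

The composition series induces a filtration of $\fb$ whose nonzero quotients are the factors of the first kind. The maps $(1-e)s$, for $s\in Q$, form a bounded family. They preserve the filtration and act on its quotients as $s$ does, hence isometrically. Split the filtration, rescale the norms on the summands so that all off-diagonal blocks of these maps have norm less than $1$, and take the maximum norm.
\end{proof}

\begin{prop}\label{prop:density}
We have $\tau(g\Gamma g^{-1})\asymp\tau(\Gamma)$.
\end{prop}
\begin{proof}
Extend the norm of Lemma \ref{lem:idem} to a maximum norm on $\fg=e\fg\oplus\fb$. Write $e=\sum_{j=1}^kq_{a_j}b_j$ with $b_j\in\ca+\bq_p1$. Near $0$ define an analytic map $\Phi$ by
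\[\exp\Phi(\xi)=\exp(q_{a_1}b_1\xi)\cdots\exp(q_{a_k}b_k\xi)\exp((1-e)\xi).\]
Its derivative at $0$ is the identity. So on small balls around $0$ it is a bijective isometry. It maps the intersection of such a ball with any $\fl=\fl(\Gamma)$ into itself, and hence onto itself by compactness. By Lemma \ref{lem:contract}, for $\xi\in\fl$ in a ball which does not depend on $\Gamma$,
\begin{equation}\label{eq:Phi}
\exp\Phi(\xi)\in\Delta\iff\exp((1-e)\xi)\in\Delta.
\end{equation}

For a small ball $\fv$ around $0$, let $\tau'(\Gamma)$ be the relative measure of $\exp^{-1}(\Delta)$ in $\fl\cap\fv$. A bijective isometry between balls of ultrametric normed spaces respects their partitions into sub-balls of any given radius, so it preserves relative measure. Since $\fl\cap\fv=(e\fl\cap\fv)\oplus(\fl\cap\fb\cap\fv)$, it follows from \eqref{eq:Phi} that $\tau'(\Gamma)$ is also the relative measure of $\exp^{-1}(\Delta)$ in $\fl\cap\fb\cap\fv$.

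For $s\in Q$ and small $\xi\in\fb$ put $\Psi_s(\xi)=(1-e)\Phi^{-1}(s\xi)$. Choose $\fv$, independently of $s$ and $\Gamma$, so small that the facts above apply on a ball containing $Q\fv$, and that $\Psi_s-(1-e)s$ has Lipschitz constant less than $1$ on $\fb\cap\fv$. Then $\Psi_s$ maps $\fl\cap\fb\cap\fv$ isometrically into $s\fl\cap\fb\cap\fv$. It is onto, because $\Psi_{s^{-1}}$ is an isometric map in the other direction and the spaces are compact. By \eqref{eq:Phi} for the lattice $s\Gamma s^{-1}$,
\[\exp\xi\in\Delta\iff\exp(s\xi)\in s\Delta s^{-1}\iff\exp\Psi_s(\xi)\in s\Delta s^{-1}.\]
Hence $\tau'(s\Gamma s^{-1})=\tau'(\Gamma)$. As $Q$ generates $G$, the function $\tau'$ is invariant under conjugation.

Finally, if $\fv$ is small enough, then $\exp\fv$ is an open subgroup of $U_p$. The numbers $\tau^{-1}$ and $\tau'^{-1}$ are the indices of the intersections of $\Delta$ with $\exp(\fl\cap\fu)$ and $\exp(\fl\cap\fv)$ in these two groups. So they differ by a factor of at most $[U_p:\exp\fv]$.
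\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sadic}]
Fix $p$. The line $[\omega_p]$ of a lattice $\Gamma$ is fixed by $\Gamma$, so it lies in the support of a $G$-invariant probability measure on $\mathbb P(\bigwedge\fg_p)$. By taking a countable convex combination we find one invariant probability measure $\nu$ whose support contains the lines of all lattices.

Let $E_1\cup\dots\cup E_k$ be the smallest finite union of linear subspaces which carries $\nu$, written without redundancy. The group $G$ permutes the $E_j$. By minimality, the restriction of $\nu$ to $\mathbb P(E_j)$ is not carried by two proper subspaces. By Furstenberg's lemma \cite[\S3.2]{Zim}, the stabilizer of such a measure in $\mathrm{PGL}(E_j)$ is compact. So for $g$ in the stabilizer of $E_j$ and $\omega\in E_j$ we have
\[\|g\omega\|\asymp|\det(g|E_j)|^{1/\dim E_j}\|\omega\|.\]

Let $G'$ be the open subgroup of finite index which stabilizes all the $E_j$, for all $p$. It does not depend on $\Gamma$. By Lemma \ref{lem:formula} and Proposition \ref{prop:density}, every lattice $\Gamma$ has a continuous homomorphism $\chi_\Gamma\colon G'\to\br_{>0}$ such that
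\[w(g\Gamma g^{-1})\asymp\chi_\Gamma(g)w(\Gamma)\qquad\text{for }g\in G'.\]
This homomorphism is bounded, hence trivial, on the lattice $\Gamma\cap G'$. So it is trivial, since no nontrivial translation of $\br$ preserves a probability measure. This proves the theorem for $g\in G'$. By \eqref{eq:change}, conjugation by one of finitely many coset representatives of $G'$ changes the weight by a bounded factor.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The inequality is part of Theorem \ref{thm:C}. For \eqref{eq:approx} it is enough to show that $w(\Gamma_n^g)$ is bounded uniformly in $g$ and in large $n$, because then $\kappa=0$.

In case (4), apply \eqref{eq:wbound} with $K$ a small neighborhood of the identity in $A_U$. In case (3) the identity component of $A_U$ is compact. So $A_U$ has a compact open subgroup, and we take it as $K$ in \eqref{eq:wbound}.

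In cases (1) and (2), the Farber condition and \eqref{eq:wbound} show that for large $n$ some conjugate of $\Gamma_n$ has weight bounded independently of $n$. In case (1) we can take $U$ normal, and then $w$ is invariant under conjugation. In case (2) we apply Theorem \ref{thm:sadic}. This is possible because groups of type $\mathrm{FP}_1$ are compactly generated \cite{CW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The group $G$ is unimodular, as it contains a lattice. Divide its Lie algebra by the radical and then by the anisotropic simple ideals, and let $R$ be the kernel of the adjoint action on the quotient. Then $R$ is amenable, and $\bar G=G/R$ is an open subgroup of finite index in the automorphism group of this quotient. By \cite[Theorem 6.6]{BQ}, a lattice $\Gamma<G$ meets $R$ in a lattice and projects to a lattice $\bar\Gamma<\bar G$.

The group $\bar G/\bar G_0$ acts properly and cocompactly on a product of Bruhat--Tits buildings. If $R$ is compact, then so does $G/G_0$, and Theorem \ref{thm:A}(2) applies.

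Assume that $R$ is not compact. Then $\beta_i(G)=0$ by \cite[Corollary E]{KPV}. The amenable group $\Gamma\cap R$ is virtually solvable by the Tits alternative. It acts properly on a fixed product of symmetric spaces and buildings of special linear groups. So $\dim H_*(\Gamma\cap R;\bq)\leq C$ by Lemma \ref{lem:solv}. In $\bar G$ the group $A_U$ is compact and torsion free for small $U$, so the weight of lattices of $\bar G$ is constant. The Hochschild--Serre spectral sequence and Proposition \ref{prop:linear} give
\[b_i(\Gamma)\leq C\covol_{\bar G}(\bar\Gamma)=C\,\frac{\covol_G(\Gamma)}{\covol_R(\Gamma\cap R)}.\]
The denominator is invariant under conjugation of $\Gamma$, since $G$ and $\bar G$ are unimodular. Along a Farber sequence it tends to infinity, because every compact subset of $R$ eventually embeds in the quotient of $R$ by some conjugate of $\Gamma_n\cap R$.
\end{proof}

\section{Counterexamples}\label{sec:counter}

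Let $L$ be as in Theorem \ref{thm:D}. We first construct a chain of lattices which is thick at one end and collapses at the other. For $L=\br$ one can take $\Lambda_k=2^k\bz$.

\begin{lem}\label{lem:chain}
There are an integer $m$ and torsion free lattices $\Lambda_k<L$, for $k\in\bz$, such that $\Lambda_{k+1}<\Lambda_k$ and $2\leq[\Lambda_k:\Lambda_{k+1}]\leq m$, and such that $\{\Lambda_n\}_{n\geq0}$ is Farber.
\end{lem}
\begin{proof}
The nilradical of $L$ is not trivial. Since $L$ has no nontrivial compact normal subgroup, the nilradical is simply connected and every lattice of $L$ meets it in a lattice; this is a result of Mostow, see \cite{Geng}. So every lattice also meets the center $V$ of the nilradical in a lattice \cite[Chapter II]{Rag}. The group $V$ is a nonzero vector group, normal in $L$.

Lattices of $L$ are finitely generated \cite{GS} and linear. By passing to a subgroup of finite index we find a lattice $\Lambda$ which is residually $p$ for some prime $p$, and such that $\Ad(\Lambda)$ is neat \cite[Theorem 6.11]{Rag}. In particular, no element of $\Ad(\Lambda)$ has a nontrivial root of unity as an eigenvalue. Let $\Lambda=\Lambda_0>\Lambda_1>\cdots$ be normal subgroups of $\Lambda$ with trivial intersection and successive indices $p$. Such a chain is Farber. For $k>0$ put
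\[\Lambda_{-k}=\Lambda\cdot p^{-k}(\Lambda\cap V).\]
Here the successive indices are $m=p^{\dim V}$.

Suppose that $x=\gamma v$ has finite order, where $\gamma\in\Lambda$ and $v\in V$. Since $\Ad(V)$ is a normal unipotent subgroup of $\Ad(L)$, the operators $\Ad x$ and $\Ad\gamma$ have the same eigenvalues. These are roots of unity, so they equal $1$, and $\Ad x=1$. Thus $x$ generates a finite central subgroup, and $x=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\ct$ be the regular tree of degree $q=2m+2$, with base vertex $t_0$. Normalize the Haar measure of $\aut(\ct)$ so that the stabilizer of $t_0$ has measure $1$. The group $G=L\times\aut(\ct)$ is unimodular. It has the noncompact amenable normal subgroup $V$, so $\beta_1(G)=0$.

Put $c_k=\covol_L(\Lambda_k)$, so that $c_{k+1}\geq2c_k$. Given $n\geq1$, choose in this order:
\begin{itemize}
\item a finite connected $q$-regular graph $\mathcal G_1$ of girth at least $n$, with $N_1$ vertices;
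\item a finite connected $q$-regular graph $\mathcal G_2$ with $N_2\geq n(N_1+3)c_n$ vertices;
\item an integer $l\geq1$ with $N_2c_{-l}\leq c_n$.
\end{itemize}

We build a graph of groups. Subdivide one edge of $\mathcal G_1$ by a vertex $u_n$, and give all vertices and edges of this graph the group $\Lambda_n$. Subdivide one edge of $\mathcal G_2$ by a vertex $u_{-l}$, and give all its vertices and edges the group $\Lambda_{-l}$. For $-l<k<n$ add a vertex $u_k$ with group $\Lambda_k$. For $-l\leq k<n$ join $u_k$ to $u_{k+1}$ by two edges with group $\Lambda_{k+1}$. All edge maps are the inclusions. At each $u_k$ the sum of the indices of the incident edge groups is even and at most $q$. Add loops with group $\Lambda_k$ at $u_k$ until this sum equals $q$.

Let $\Gamma_n$ be the fundamental group of this graph of groups. Its Bass--Serre tree is $\ct$, and it is torsion free because the vertex groups are. There is a homomorphism $\Gamma_n\to L$ which is the inclusion on the vertex groups and kills the stable letters. Together with the action on $\ct$, it gives a homomorphism $\Gamma_n\to G$. Every vertex stabilizer maps isomorphically to a lattice of $L$, so this homomorphism is injective with discrete image.

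The orbits of $L\times\aut(\ct)_{t_0}$ on $\Gamma_n\backslash G$ correspond to the vertices of the graph. A vertex with group $\Lambda_k$ gives an orbit of measure $c_k$, which fibers over $\Lambda_k\backslash L$ with compact fibers. So $\Gamma_n$ is a lattice, it is cocompact when $L=\br$, and
\[\covol(\Gamma_n)=N_1c_n+\sum_{k=-l}^nc_k+N_2c_{-l}\leq(N_1+3)c_n.\]
On the other hand, $\Gamma_n$ surjects onto the fundamental group of $\mathcal G_2$. Therefore
\[b_1(\Gamma_n)\geq N_2(q/2-1)\geq n\covol(\Gamma_n).\]

It remains to check the Farber condition. Fix $r$ and a compact set $K\subseteq L$, and put $K'=K\times\{a\colon d(at_0,t_0)\leq r\}$. Let $n>2r+1$, and let $u$ be a vertex of $\mathcal G_1$ at distance more than $r$ from $u_n$. The ball of radius $r$ around a lift of $u$ to $\ct$ injects into the quotient graph. So an element of $\Gamma_n$ which moves the lift by at most $r$ fixes it. In the orbit corresponding to $u$, the proportion of points $\Gamma_ng$ with $\Gamma_n^g\cap K'\not\subseteq\{1\}$ thus equals the analogous proportion for $\Lambda_n$ and $K$, which tends to $0$. All but boundedly many vertices of $\mathcal G_1$ are of this kind, and $N_1\to\infty$. Hence the relative measure of the union of these orbits tends to $1$.
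\end{proof}

\begin{rmk}
Take $L=\br$ and $N_2\geq n^i(N_1+3)c_n$. Then the groups $\Gamma_n\times(n\bz)^{i-1}$ form a Farber sequence of torsion free cocompact lattices in $\br^i\times\aut(\ct)$ along which $b_i/\covol$ tends to infinity. So \eqref{eq:approx} can fail in any degree $i\geq1$. Moreover, the minimal number of generators is at least $b_1$. Hence it too can grow faster than the covolume along a torsion free Farber sequence in a compactly generated group.
\end{rmk}

\end{document}
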